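\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Mat}{\mathrm M}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\dif}{{\,\mathrm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fdim}{\dim_{\rm F}}
\newcommand{\cdim}{\dim_{\rm FC}}
\newcommand{\hdim}{\dim_{\rm H}}

\begin{document}

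\title[Badly approximable and singular matrices]
{Fourier dimension of badly approximable and singular matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Bad_{m,n}$ and $\Sing_{m,n}$ be the sets of badly approximable and of singular $m\times n$ matrices. We show that
\[
\fdim\Bad_{m,n}=\frac{2mn}{m+n}\quad\text{whenever $m+n$ divides $mn$},
\]
so that the upper bound of Hambrook and Yu is attained. This covers $2\times2$ matrices and all square matrices of even size. Except when $m=n=2$, we obtain the same formula for $\Sing_{m,n}$. Both formulas also hold for the compact Fourier dimension. For arbitrary $m$ and $n$, we find the Fourier dimension of $\Sing_{m,n}$ up to an error of at most $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Mat_{m,n}$ be the space of real $m\times n$ matrices, and let $|\cdot|$ be the Euclidean norm. By Dirichlet's theorem, there is a constant $C$ such that for any $A\in\Mat_{m,n}$ and all large $Q$, the inequalities
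\begin{equation}\label{eq:dirichlet}
|Aq-p|\le CQ^{-n/m},\qquad 0<|q|\le Q
\end{equation}
have a solution $(p,q)\in\Z^m\times\Z^n$. Two classical null sets describe the extreme behaviour in this theorem. The set of \emph{badly approximable} matrices is
\[
\Bad_{m,n}=\Big\{A\in\Mat_{m,n}:\inf_{p\in\Z^m,\ q\in\Z^n\setminus\{0\}}|q|^{n/m}|Aq-p|>0\Big\}.
\]
The set $\Sing_{m,n}$ of \emph{singular} matrices, in the sense of Khintchine \cite{Khi}, consists of those $A$ such that, for every $C>0$, the system \eqref{eq:dirichlet} is solvable for all large $Q$. Throughout the paper we write
\[
\kappa=\frac{mn}{m+n}.
\]

The Hausdorff dimensions of both sets are known. Jarn\'ik \cite{Jar}, for $m=n=1$, and Schmidt \cite{Sch}, in general, proved that
\begin{equation}\label{eq:schmidt}
\hdim\Bad_{m,n}=mn.
\end{equation}
For $mn>1$ one has $\hdim\Sing_{m,n}=mn-\kappa$. This is due to Cheung \cite{Che} and Cheung and Chevallier \cite{CC} for vectors. For matrices, the upper bound is due to Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and the lower bound to Das, Fishman, Simmons and Urba\'nski \cite{DFSU}.

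A finer question is how fast the Fourier transform of a measure on one of these sets can decay.

\begin{definition}[Fourier dimension]
Let $E\subset\R^D$ be a Borel set. Its \emph{Fourier dimension} $\fdim E$ is the supremum of all $\beta\in[0,D]$ for which some Borel probability measure $\mu$ satisfies $\mu(E)=1$ and
\[
|\widehat\mu(\xi)|\ll(1+|\xi|)^{-\beta/2},\qquad\xi\in\R^D.
\]
The \emph{compact Fourier dimension} $\cdim E$ is obtained by requiring in addition that $\supp\mu$ be a compact subset of $E$.
\end{definition}

\begin{remark}
One always has $\cdim E\le\fdim E\le\hdim E$, and $E$ is called a Salem set when its Fourier and Hausdorff dimensions agree. The first two quantities can differ, see Ekstr\"om, Persson and Schmeling \cite{EPS}, and both are in common use. We prove our lower bounds for $\cdim$ and our upper bounds for $\fdim$, so the results hold with either convention.
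\end{remark}

For well-approximable sets the Fourier dimension is understood. Kaufman \cite{Kau81} treated numbers, Hambrook \cite{Ham} and Hambrook and Yu \cite{HY} treated matrices, and Cai and Hambrook \cite{CH} allowed general approximation functions. These are limsup sets. A measure on them has to satisfy a condition only along a very sparse sequence of scales, and those scales can be handled one at a time.

Much less is known for badly approximable and singular matrices, where a condition is imposed at every scale. Using continued fractions, Kaufman \cite{Kau80} showed that $\cdim\Bad_{1,1}>0$. His estimate was improved by Queff\'elec and Ramar\'e \cite{QR} and extended to Gibbs measures by Jordan and Sahlsten \cite{JS}. Whether $\Bad_{1,1}$ is a Salem set is a well-known problem, see \cite{HY,TZ}. Hambrook and Yu \cite{HY} proved that $\Bad_{m,n}$ is not a Salem set when $mn>1$. Their argument gives
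\begin{equation}\label{eq:HY}
\cdim\Bad_{m,n}\le\frac{2mn}{m+n}.
\end{equation}

This leaves the question whether \eqref{eq:HY} is sharp. We have not found in the literature any pair $(m,n)$ for which the Fourier dimension of $\Bad_{m,n}$ has been computed, nor any pair with $mn>1$ for which that of $\Sing_{m,n}$ has been computed. Our main result gives both for an infinite family of pairs.

\begin{theorem}\label{thm:main}
Suppose that $m+n$ divides $mn$. Then
\[
\fdim\Bad_{m,n}=\cdim\Bad_{m,n}=\frac{2mn}{m+n}.
\]
If moreover $(m,n)\ne(2,2)$, then
\[
\fdim\Sing_{m,n}=\cdim\Sing_{m,n}=\frac{2mn}{m+n}.
\]
\end{theorem}

In particular, $\fdim\Bad_{n,n}=n$ for every even $n$. The hypothesis holds for all pairs $(m,n)=(ka(a+b),kb(a+b))$ with $a,b,k\in\N$, so every ratio $m/n$ occurs infinitely often. Theorem~\ref{thm:main} follows from bounds which need no such hypothesis.

\begin{theorem}\label{thm:bounds}
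Let $m,n\ge1$.
\begin{enumerate}[\upshape (1)]
\item We have $\fdim(\Bad_{m,n}\cup\Sing_{m,n})\le2\kappa$.
\item If $s\le\kappa$ is a positive integer with $m\mid sn$ or $n\mid sm$, then $\cdim\Bad_{m,n}\ge2s$.
\item If $(m,n)\ne(2,2)$, then $\cdim\Sing_{m,n}\ge2\lfloor\kappa\rfloor$.
\end{enumerate}
\end{theorem}

For odd $n$, this places the Fourier dimensions of $\Bad_{n,n}$ and $\Sing_{n,n}$ in $[n-1,n]$. Part (1) also shows that $\Sing_{m,n}$ is not a Salem set when $m+n\ge4$.

\begin{remark}\label{r:idea}
The main difficulty is to find cancellation in a measure that is constrained at all scales. We avoid it by giving up Hausdorff dimension and working on the matrices of rank $\kappa$. The case $m=n=2$ shows the mechanism. If $x$ and $y$ are badly approximable numbers, then
\[
A=t\begin{pmatrix}1&x\\y&xy\end{pmatrix}
\]
is badly approximable for \emph{every} $t\ne0$. So $t$ can be given a smooth distribution. After integration in $t$, it remains to bound the probability that $\xi_{11}+\xi_{12}x+\xi_{21}y+\xi_{22}xy$ is small. This needs no Fourier decay in $x$ or $y$, only the Frostman measures supplied by \eqref{eq:schmidt}. For singular matrices, which do not have full dimension, a substitute for the Frostman measure has to be constructed.

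Integrating along flat pieces and then using non-concentration of their directions is the method of Oberlin \cite{Obe} and of Fraser, Harris and Kroon \cite{FHK} for Kakeya-type sets. The matrices of rank at most $s$ form a pencil in the sense of Aka, Breuillard, Rosenzweig and de Saxc\'e \cite{ABRS}, and this pencil is constraining when $s<\kappa$. We use the borderline case $s=\kappa$. Such borderline varieties appear as obstructions to equidistribution in the work of Yang \cite{Yang}.
\end{remark}

\begin{remark}
Since the rank is an integer, our method does not give the exact value when $\kappa\notin\N$. In particular, it gives no lower bound for numbers or vectors. We also do not determine $\fdim\Sing_{2,2}$.
\end{remark}

\subsection{Organization}
Section~\ref{s:pre} recalls some facts about lattices and proves the upper bound. Section~\ref{s:aux} introduces the family of matrices that we use, describes its Diophantine properties, and proves the key Fourier estimate (Proposition~\ref{p:key}). Section~\ref{s:con} constructs the required measure on singular matrices and completes the proofs of the theorems.

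\section{Preliminaries}\label{s:pre}

\subsection{Notation}
We write $a\ll b$ if $|a|\le Cb$ for some constant $C$, and $a\asymp b$ if $a\ll b\ll a$. A subscript, as in $\ll_d$, means that the constant depends only on that subscript. The closed ball of radius $r$ about the origin is denoted by $B_r$.

For a matrix $A$, the symbol $|A|$ denotes its operator norm. Balls, distances and Lebesgue measure in $\Mat_{m,n}$ refer to the inner product $\langle\xi,A\rangle=\operatorname{tr}(\xi^\top A)$, and
\[
\widehat\mu(\xi)=\int e^{-2\pi i\langle\xi,A\rangle}\dif\mu(A),\qquad\xi\in\Mat_{m,n}.
\]
For a unit vector $b\in\R^n$ and any $z\in\R^m$, the number $|Ab-z|$ is the distance from $A$ to the affine subspace $\{A':A'b=z\}$, which has codimension $m$.

By the classical transference theorems \cite[Chapter V]{Cas}, a matrix is badly approximable, respectively singular, if and only if its transpose is. So all the dimensions considered here are symmetric in $m$ and $n$.

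\subsection{Lattices}\label{ss:lattices}
Let $\Delta$ be a lattice of rank $k$ in a Euclidean space, with successive minima $\lambda_1(\Delta)\le\dots\le\lambda_k(\Delta)$. We use Minkowski's second theorem and the standard counting bound (see \cite{Henk}):
\begin{equation}\label{eq:minkowski}
\prod_{i=1}^k\lambda_i(\Delta)\asymp_k\covol(\Delta),\qquad
\#(\Delta\cap B_r)\ll_k\prod_{i=1}^k\Big(1+\frac r{\lambda_i(\Delta)}\Big).
\end{equation}

Put $N=m+n$. For $T>0$ and $A\in\Mat_{m,n}$, define linear maps of $\R^N=\R^m\times\R^n$ by
\[
g_T(x,y)=(T^{n/N}x,\,T^{-m/N}y),\qquad u_A(x,y)=(x+Ay,\,y).
\]
They have determinant $1$ and satisfy $g_Tu_A=u_{TA}g_T$. We write $\Lambda_T(A)=g_Tu_A\Z^N$.

\begin{lemma}[Dani \cite{Dani}]\label{l:dani}
A matrix $A$ is badly approximable if and only if $\inf_{T\ge1}\lambda_1(\Lambda_T(A))>0$. It is singular if and only if $\lambda_1(\Lambda_T(A))\to0$ as $T\to\infty$.
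\end{lemma}

\subsection{The upper bound}
For $\varphi\in C_c^\infty(\R^N)$, let
\[
\mathcal S_T\varphi(A)=\sum_{w\in\Lambda_T(A)\setminus\{0\}}\varphi(w).
\]
As in the lattice counting argument of \cite{HY}, only frequencies of rank one enter the mean of this sum.

\begin{lemma}\label{l:siegel}
Let $\nu$ be a finite measure on $\Mat_{m,n}$ with $|\widehat\nu(\xi)|\ll(1+|\xi|)^{-\alpha}$ for some $\alpha>\kappa$. Then, for every $\varphi\in C_c^\infty(\R^N)$,
\[
\lim_{T\to\infty}\int\mathcal S_T\varphi\dif\nu=\nu(\Mat_{m,n})\int_{\R^N}\varphi.
\]
\end{lemma}

\begin{proof}
Since $\kappa<\min\{m,n\}$, we may assume that $\alpha<\min\{m,n\}$. Put $K=T^{n/N}$ and $Q=T^{m/N}$, so that $KQ=T$ and $K^m=Q^n=T^\kappa$. Let $\widetilde\varphi$ be the Fourier transform of $\varphi$ in its first $m$ variables. For large $T$, the vectors $g_T(p,0)$ with $p\in\Z^m\setminus\{0\}$ lie outside $\supp\varphi$. Poisson summation in $p$ then gives
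\[
\int\mathcal S_T\varphi\dif\nu
=K^{-m}\sum_{q\in\Z^n\setminus\{0\}}\ \sum_{k\in\Z^m}\widetilde\varphi\Big(\frac kK,\frac qQ\Big)\,\widehat\nu(-kq^\top).
\]
The terms with $k=0$ form a Riemann sum, which tends to the stated limit. Since $|kq^\top|=|k||q|$, the other terms contribute
\[
\ll K^{-m}\sum_{0<|q|\ll Q}|q|^{-\alpha}\sum_{k\ne0}|k|^{-\alpha}\Big(1+\frac{|k|}K\Big)^{-m}
\ll K^{-\alpha}Q^{n-\alpha}=T^{\kappa-\alpha}.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:upper}
Let $\mu$ be a probability measure on $\Mat_{m,n}$ with $|\widehat\mu(\xi)|\ll(1+|\xi|)^{-\alpha}$ for some $\alpha>\kappa$. Then $\mu(\Sing_{m,n})=\mu(\Bad_{m,n})=0$.
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(\Mat_{m,n})$ be non-negative. The measure $\chi\mu$ has Fourier transform $\widehat\chi*\widehat\mu$, so Lemma~\ref{l:siegel} applies to it.

\medskip\noindent\textbf{Singular matrices.}
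Take $\varphi\ge\mathbf 1_{B_1}$. The multiples of a shortest vector show that $\mathcal S_T\varphi(A)\ge\lfloor1/\lambda_1(\Lambda_T(A))\rfloor$, which tends to infinity for singular $A$. The integrals $\int\chi\,\mathcal S_T\varphi\dif\mu$ stay bounded as $T\to\infty$. By Fatou's lemma, $\chi\mu$ vanishes on $\Sing_{m,n}$. Since $\chi$ is arbitrary, so does $\mu$.

\medskip\noindent\textbf{Badly approximable matrices.}
By Lemma~\ref{l:dani}, it suffices to show, for each $0<r<1$, that the closed set
\[
E_r=\{A:\lambda_1(\Lambda_T(A))\ge2r\text{ for all }T\ge1\}
\]
is null. Let $\Lambda\subset\R^N$ be a lattice of covolume $1$ and let $0<\rho<1$. By Hadamard's inequality, $\Lambda\cap B_r$ lies in a hyperplane. It can therefore be covered by at most $D=C_N\rho^{1-N}$ sets of diameter at most $\rho r$, where $C_N$ depends only on $N$. Taking differences within each of these sets gives
\begin{equation}\label{eq:cover}
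\#(\Lambda\cap B_r)\le D\cdot\#(\Lambda\cap B_{\rho r}).
\end{equation}
Choose smooth functions with $\mathbf 1_{B_{r/2}}\le\varphi_1\le\mathbf 1_{B_r}$ and $\mathbf 1_{B_{\rho r}}\le\varphi_2\le\mathbf 1_{B_{2\rho r}}$, and put $\varphi=\varphi_1-D\varphi_2$. Since $D\int\varphi_2\ll_N\rho r^N$, we can fix $\rho$ so small that $I=\int\varphi>0$.

By \eqref{eq:cover}, $\mathcal S_T\varphi\le D$ everywhere. On $E_r$ we have $\mathcal S_T\varphi\le0$ for all $T\ge1$. So Lemma~\ref{l:siegel} yields
\[
I\int\chi\dif\mu\le D\int_{\Mat_{m,n}\setminus E_r}\chi\dif\mu.
\]
As $\chi$ is arbitrary, $I\mu$ is dominated by a measure that vanishes on $E_r$. Hence $\mu(E_r)=0$.
\end{proof}

\section{Auxiliary estimates}\label{s:aux}

We first describe a family of matrices in which one block of parameters has no effect on the Diophantine properties. We then show that a smooth distribution on this block produces Fourier decay.

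\subsection{Matrices with a free block}
Fix integers $s,l\ge1$ with $s<m$ and $s+l\le n$, and put $h=n-s-l$. Given
\[
X\in\Mat_{s,l},\qquad Y\in\Mat_{m-s,s},\qquad Z\in\Mat_{m-s,h},\qquad G=(G_1\ \ G_2)\in\Mat_{s,s+h},
\]
where $G_1$ is square, define
\[
U_Y=\begin{pmatrix}I_s\\Y\end{pmatrix}\in\Mat_{m,s},\qquad
V_X=\begin{pmatrix}I_s&X&0\\0&0&I_h\end{pmatrix}\in\Mat_{s+h,n},
\]
and
\begin{equation}\label{eq:family}
A=U_YGV_X+\begin{pmatrix}0&0&0\\0&0&Z\end{pmatrix}\in\Mat_{m,n}.
\end{equation}
When $h=0$, the blocks $Z$, $G_2$ and $I_h$ are absent, and $A=U_YG\,(I_s\ \ X)$ has rank at most $s$. Only this case is needed for Theorem~\ref{thm:main}.

\begin{lemma}\label{l:bad}
Suppose that $l/s=n/m$. If $X\in\Bad_{s,l}$, $(Y\ \ Z)\in\Bad_{m-s,n-l}$ and $G_1$ is invertible, then the matrix \eqref{eq:family} belongs to $\Bad_{m,n}$.
\end{lemma}

\begin{proof}
Put $\omega=n/m$, and note that $l/s=(n-l)/(m-s)=\omega$. Implied constants in this proof may depend on $X,Y,Z,G$. Let
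\[
q=(q_1,q_2,q_3)\in\Z^s\times\Z^l\times\Z^h,\qquad p=(p_1,p_2)\in\Z^s\times\Z^{m-s},
\]
with $q\ne0$. We must show that $|Aq-p|\gg|q|^{-\omega}$. We may assume that $|Aq-p|\le1$, and then $|p|\ll|q|$. With $w=G_1(q_1+Xq_2)+G_2q_3$, we have $Aq-p=(e_1,e_2)$, where
\[
e_1=w-p_1,\qquad e_2=Yw+Zq_3-p_2.
\]

\noindent\textbf{Case 1: $(p_1,q_3)\ne0$.} Since $(Y\ \ Z)$ is badly approximable,
\[
|Aq-p|\gg|e_2-Ye_1|=|Yp_1+Zq_3-p_2|\gg|(p_1,q_3)|^{-\omega}\gg|q|^{-\omega}.
\]

\noindent\textbf{Case 2: $(p_1,q_3)=0$.} Now $e_1=G_1(q_1+Xq_2)$, so $|Aq-p|\gg|q_1+Xq_2|$. If $q_2\ne0$, this is $\gg|q|^{-\omega}$ because $X$ is badly approximable. If $q_2=0$, it equals $|q_1|\ge1$.
\end{proof}

\begin{lemma}\label{l:sing}
Let $h=0$. Suppose that either $s<\kappa$, or $s=\kappa$ and $X\in\Sing_{s,l}$. Then the matrix \eqref{eq:family} belongs to $\Sing_{m,n}$ for all $Y$ and $G$.
\end{lemma}

\begin{proof}
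Here $l=n-s$, so $l/s>n/m$ in the first case and $l/s=n/m$ in the second. Let $0<\ve<1$. For all large $Q$ there are $q_1\in\Z^s$ and $q_2\in\Z^l$ with
\[
|q_1+Xq_2|\le\ve Q^{-n/m},\qquad0<|q_2|\le Q.
\]
This follows from Dirichlet's theorem for $X$ in the first case, and from the singularity of $X$ in the second. The vector $q=(q_1,q_2)$ satisfies $0<|q|\ll Q$ and $|Aq|\ll\ve Q^{-n/m}$, with constants independent of $\ve$ and $Q$. Hence $A$ is singular.
\end{proof}

\subsection{Spread measures}
The following is the only property that we need from the distributions of $X$ and $Y^\top$.

\begin{definition}
Let $t>0$. A compactly supported probability measure $\sigma$ on $\Mat_{s,l}$ is \emph{$t$-spread} if
\[
\sigma\{X:|Xb-z|\le\delta\}\ll\delta^t
\]
uniformly over all unit vectors $b\in\R^l$, all $z\in\R^s$ and all $\delta>0$.
\end{definition}

For example, normalized Lebesgue measure on a ball is $s$-spread.

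\begin{lemma}\label{l:frostman}
Let $a,b\ge1$ and $1\le s\le ab$ be integers, and let $0<t<s$. There is a probability measure, supported on a compact subset of $\Bad_{a,b}$, which gives mass $\ll\delta^t$ to the $\delta$-neighbourhood of any affine subspace of codimension $s$. The bound is uniform in $\delta>0$ and in the subspace.
\end{lemma}

\begin{proof}
By \eqref{eq:schmidt} and Frostman's lemma \cite[Theorem 8.8]{Mat}, some compact subset of $\Bad_{a,b}$ supports a probability measure giving mass $\ll\delta^{ab-s+t}$ to every ball of radius $\delta$. For $\delta\le1$, the part of the neighbourhood that lies in this compact set is covered by $\ll\delta^{-(ab-s)}$ such balls.
\end{proof}

\begin{lemma}\label{l:moment}
Let $\sigma$ be $t$-spread and $0<\alpha<t$. Then, for all non-zero $b=(b_1,b_2)\in\R^s\times\R^l$,
\[
\int|b_1+Xb_2|^{-\alpha}\dif\sigma(X)\ll|b|^{-\alpha}.
\]
\end{lemma}

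\begin{proof}
Let $C\ge1$ bound $|X|$ on $\supp\sigma$. If $|b_1|\ge2C|b_2|$, then $|b_1+Xb_2|\ge|b_1|/2\gg|b|$ on $\supp\sigma$. Otherwise $|b_2|\gg|b|$. In that case the set where $|b_1+Xb_2|\le2^{-j}|b_2|$ has mass $\ll2^{-jt}$, so the integral is
\[
\ll|b_2|^{-\alpha}\sum_{j\ge0}2^{j(\alpha-t)}\ll|b|^{-\alpha}.\qedhere
\]
\end{proof}

\subsection{Key estimate}
Fix a smooth probability density $\phi$ on $\Mat_{s,s+h}$ with compact support in $\{G:\det G_1\ne0\}$.

\begin{proposition}\label{p:key}
Let $X$, $(Y\ \ Z)$ and $G$ be independent random matrices. Suppose that $G$ has density $\phi$, and that the laws of $X$ and of $Y^\top$ are $t$-spread. Then the law $\mu$ of the matrix \eqref{eq:family} satisfies
\[
|\widehat\mu(\xi)|\ll(1+|\xi|)^{-\alpha}\qquad\text{for every }0<\alpha<t.
\]
\end{proposition}

\begin{proof}
For $a=(a_1,a_2)\in\R^m$ and $b=(b_1,b_2,b_3)\in\R^n$, we have $U_Y^\top a=a_1+Y^\top a_2$ and $V_Xb=(b_1+Xb_2,\,b_3)$. Lemma~\ref{l:moment} gives
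\begin{equation}\label{eq:moments}
\mathbb E\,|U_Y^\top a|^{-\alpha}\ll|a|^{-\alpha},\qquad\mathbb E\,|V_Xb|^{-\alpha}\ll|b|^{-\alpha}.
\end{equation}
For the second bound, note that it is trivial if $|b_3|\ge|b|/2$, and that otherwise $|(b_1,b_2)|\ge|b|/2$.

The bounds \eqref{eq:moments} remain true when $a$ and $b$ are replaced by fixed matrices. Indeed, for a matrix $F$, choose a unit vector $e$ with $|Fe|=|F|$. Then $|U_Y^\top F|\ge|U_Y^\top(Fe)|$, and likewise for $V_X$.

Now $\langle\xi,U_YGV_X\rangle=\langle U_Y^\top\xi V_X^\top,G\rangle$, and the second term in \eqref{eq:family} does not involve $G$. We integrate first in $G$, using $|\widehat\phi(\zeta)|\ll|\zeta|^{-\alpha}$, then in $Y$, and then in $X$. For $\xi\ne0$ this gives
\[
|\widehat\mu(\xi)|\le\mathbb E\,\big|\widehat\phi(U_Y^\top\xi V_X^\top)\big|
\ll\mathbb E\,|U_Y^\top\xi V_X^\top|^{-\alpha}
\ll\mathbb E\,|\xi V_X^\top|^{-\alpha}
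=\mathbb E\,|V_X\xi^\top|^{-\alpha}\ll|\xi|^{-\alpha}.
\]
Since also $|\widehat\mu|\le1$, the proof is complete.
\end{proof}

\section{Construction of the measures}\label{s:con}

For badly approximable matrices, Lemma~\ref{l:frostman} already provides the input to Proposition~\ref{p:key}. Most of this section is devoted to the input for singular matrices.

\begin{proposition}\label{p:singular}
Let $2\le s\le l$ and $0<t<s$. Then there is a $t$-spread measure $\sigma$ on $\Mat_{s,l}$ with $\supp\sigma\subset\Sing_{s,l}$.
\end{proposition}

As in Khintchine's construction \cite{Khi}, we pass from one rational affine subspace $\{X:Xq=p\}$ to the next. As in \cite{Che,CC}, we control the lattice obtained by projecting along the current short vector. To make the measure spread, we observe that the constraint $Xq=p$ leaves $Xb$ free unless $b$ is nearly parallel to $q$. We let the direction of $q$ run through a long periodic list, so that any given $b$ is affected at only a small proportion of the steps.

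\subsection{Choice of parameters}
Until Section~\ref{ss:end}, the notation $g_T$, $u_X$, $\Lambda_T(X)$ of Section~\ref{ss:lattices} is used with $(s,l)$ in place of $(m,n)$. Put $d=s+l$, so that
\[
g_T(x,y)=(T^{l/d}x,\,T^{-s/d}y),\qquad(x,y)\in\R^s\times\R^l.
\]
We identify $\R^l$ with $\{0\}\times\R^l$. For non-zero vectors $v,w$, let $\angle(v,w)\in[0,\pi/2]$ be the angle between the lines they span.

Fix an integer $P\ge2$ with
\begin{equation}\label{eq:P}
t<s(1-1/P).
\end{equation}
Since $l\ge2$, there are pairwise non-parallel unit vectors $\theta_0,\dots,\theta_{P-1}\in\R^l$, with $\theta_0$ a coordinate vector. Extend this list to a sequence $(\theta_j)_{j\ge0}$ of period $P$. Fix $0<\eta<1/10$ such that
\begin{equation}\label{eq:angles}
\angle(\theta_i,\theta_j)>4\eta\qquad\text{whenever }i\not\equiv j\pmod P.
\end{equation}
Two further constants, a small $c\in(0,1)$ and then a large $H\ge2$, will be chosen in the proof of Lemma~\ref{l:step}.

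\begin{definition}
Let $L\ge1$. A pair $(\Lambda,v)$ is \emph{$L$-admissible} if $\Lambda\subset\R^d$ is a lattice of covolume $1$, $v\in\R^l$ is a primitive vector of $\Lambda$, and
\[
|v|=L^{1-d},\qquad\dist(w,\R v)\ge cL\quad\text{for all }w\in\Lambda\setminus\Z v.
\]
\end{definition}

\subsection{A single step}
Let $(\Lambda,v)$ be $L$-admissible, and let $\theta\in\R^l$ be a unit vector with $\angle(v,\theta)>\eta$. In this subsection, implied constants without a subscript may depend on $d$, $c$ and $\eta$, but not on $H$, $L$, $\Lambda$, $v$ or $\theta$.

The projection of $\Lambda$ to $v^\perp$ has covolume $L^{d-1}$ and first minimum at least $cL$. By \eqref{eq:minkowski}, all its minima are $\ll L$. Since $|v|\le L$, it follows that
\begin{equation}\label{eq:last}
\lambda_d(\Lambda)\ll L.
\end{equation}
Thus every point of $\R^d$ lies within $O(L)$ of $\Lambda$. Apply this to the point $CL\theta$, with $C$ a large constant, and pass to a primitive vector on the line through the resulting lattice point. We obtain a primitive vector
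\begin{equation}\label{eq:new}
v'=(x',y')\in\Lambda,\qquad\angle(v',\theta)\le\eta,\qquad|v'|\ll L.
\end{equation}
As $\angle(v,\theta)>\eta$, we have $v'\notin\R v$, and so $|v'|\ge cL$. Consequently,
\begin{equation}\label{eq:y}
|x'|\le\tfrac12|y'|,\qquad\angle(y',\theta)\le\eta,\qquad\tfrac12cL\le|y'|\ll L.
\end{equation}

Put $L'=HL$, and define $R$ by
\begin{equation}\label{eq:R}
R^{-s/d}|y'|=(L')^{1-d}.
\end{equation}
Then $R^{s/d}\ge cH^{d-1}/2$, so $R\ge2$ once $H$ is large. Let
\[
X_*=-\frac{x'(y')^\top}{|y'|^2},\qquad\mathcal W=\{W\in\Mat_{s,l}:Wy'=0\}\cap B_{1/2}.
\]
Every $X\in X_*+\mathcal W$ satisfies $|X|\le1$ and $u_Xv'=y'$. We give $\mathcal W$ its normalized Lebesgue measure $\mathbb P_{\mathcal W}$. If $e\in\R^l$ is a unit vector orthogonal to $y'$, then $W\mapsto We$ is, up to an isometry, an orthogonal projection of $\{W:Wy'=0\}$ onto an $s$-dimensional subspace. Hence
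\begin{equation}\label{eq:slab}
\mathbb P_{\mathcal W}\{|Wy-z|\le\delta\}\ll_d\Big(\frac{\delta}{\dist(y,\R y')}\Big)^s
\qquad\text{for }y\in\R^l\setminus\R y',\ z\in\R^s,\ \delta>0.
\end{equation}

\begin{lemma}\label{l:step}
The constants $c$ and $H$ can be chosen, depending only on $d$ and $\eta$, so that the pair
\[
\big(g_Ru_{X_*+W}\Lambda,\ g_Ry'\big)
\]
is $L'$-admissible for a set of $W\in\mathcal W$ of measure at least $1/2$.
\end{lemma}

\begin{proof}
The vector $g_Ry'\in\R^l$ is primitive in the new lattice, and it has length $(L')^{1-d}$ by \eqref{eq:R}. It remains to check the distance condition.

Let $\pi$ be the orthogonal projection of $\R^d$ onto $(y')^\perp$, and let $\Delta=\pi(u_{X_*}\Lambda)$. This lattice has rank $d-1$ and covolume $|y'|^{-1}\asymp L^{-1}$. Write $\lambda_i=\lambda_i(\Delta)$. By \eqref{eq:last}, $\lambda_{d-1}\ll L$. Since $v\notin\R v'$, the vector $\pi(u_{X_*}v)$ is non-zero, so $\lambda_1\ll L^{1-d}$. The product of the minima is $\asymp L^{-1}=L^{1-d}L^{d-2}$. These three facts force
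\begin{equation}\label{eq:shape}
\lambda_1\asymp L^{1-d},\qquad\lambda_2\asymp\dots\asymp\lambda_{d-1}\asymp L.
\end{equation}
From \eqref{eq:minkowski} we deduce that
\begin{equation}\label{eq:count}
\#(\Delta\cap B_r)\ll\frac r{\lambda_1}\ \text{ if }\lambda_1\le r\le\lambda_{d-1},\qquad
\#(\Delta\cap B_r)\ll_dr^{d-1}|y'|\ \text{ if }r\ge\lambda_{d-1}.
\end{equation}
Note that the second constant does not depend on $c$.

The projection $\pi$ commutes with $g_R$, and with $u_W$ for $W\in\mathcal W$. So if admissibility fails for $W$, then $|g_Ru_Ww|<cL'$ for some $w=(x,y)\in\Delta\setminus\{0\}$. This implies that
\begin{equation}\label{eq:fail}
|x+Wy|\le r_0:=cL'R^{-l/d},\qquad|y|\le r_1:=cL'R^{s/d}.
\end{equation}
Using $l\ge s$, \eqref{eq:R} and \eqref{eq:y}, we find that
\begin{equation}\label{eq:r0}
r_0\le cL'R^{-s/d}\le2H^{2-d}L^{1-d},\qquad r_0^s\,r_1^{l-1}\,|y'|=c^{d-1}.
\end{equation}
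By \eqref{eq:shape}, $r_0/\lambda_1\ll H^{2-d}$. In particular, $r_0\le\lambda_1/2$ for large $H$.

Suppose that $w\in\Delta\setminus\{0\}$ satisfies \eqref{eq:fail} for some $W\in\mathcal W$. Then $|w|\le r_0+2|y|\le|w|/2+2|y|$, so $|w|\le4|y|\le4r_1$. Since $y$ is orthogonal to $y'$, the bound \eqref{eq:slab} shows that this $w$ satisfies \eqref{eq:fail} with probability $\ll_d(r_0/|w|)^s$.

We sum over the shells $r/2<|w|\le r$, where $r=2^i\lambda_1\le8r_1$ and $i\ge0$, using \eqref{eq:count}. Since $s\ge2$, the shells with $r\le\lambda_{d-1}$ contribute
\[
\ll\sum_{r}\frac r{\lambda_1}\Big(\frac{r_0}r\Big)^s\ll\Big(\frac{r_0}{\lambda_1}\Big)^s\ll H^{-s(d-2)}.
\]
Since $l\ge2$, the remaining shells contribute
\[
\ll_d\sum_rr^{d-1}|y'|\Big(\frac{r_0}r\Big)^s\ll_dr_0^s\,r_1^{l-1}\,|y'|=c^{d-1}.
\]
First choose $c$, depending only on $d$, so that the second contribution is at most $1/4$. Then choose $H$ so large that $R\ge2$, $r_0\le\lambda_1/2$, and the first contribution is at most $1/4$.
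\end{proof}

\subsection{A spread measure on singular matrices}

\begin{proof}[Proof of Proposition~\ref{p:singular}]
From now on, implied constants may depend on all the fixed parameters, including $H$. We construct random $H^j$-admissible pairs $(\Lambda^{(j)},v_j)$ with $\angle(v_j,\theta_j)\le\eta$. We start with $(\Lambda^{(0)},v_0)=(\Z^d,\theta_0)$.

Suppose that $(\Lambda^{(j-1)},v_{j-1})$ is given. By \eqref{eq:angles}, the preceding subsection applies with $L=H^{j-1}$ and $\theta=\theta_j$. Denote the resulting objects by $v_j'$, $y_j'$, $R_j$, $X_{*,j}$ and $\mathcal W_j$. Choose $W_j$ uniformly from the subset of $\mathcal W_j$ given by Lemma~\ref{l:step}, and put
\[
X_j=X_{*,j}+W_j,\qquad\Lambda^{(j)}=g_{R_j}u_{X_j}\Lambda^{(j-1)},\qquad v_j=g_{R_j}y_j'.
\]
Each lattice is thus given as an image of $\Z^d$. To make the choices measurable, we always take the first vector satisfying \eqref{eq:new} in a fixed enumeration of $\Z^d$. Then $y_j'$, $R_j$ and $X_{*,j}$ are determined by $X_1,\dots,X_{j-1}$, and the conditional law of $W_j$ is at most $2\mathbb P_{\mathcal W_j}$.

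Let $T_0=1$ and $T_j=R_1\cdots R_j$, and define
\[
S_j=\sum_{i=1}^j\frac{X_i}{T_{i-1}},\qquad X=\lim_{j\to\infty}S_j,\qquad E_j=T_j(X-S_j).
\]
Since $|X_i|\le1$ and $R_i\ge2$, the limit exists. Using $g_Tu_A=u_{TA}g_T$, we obtain
\begin{equation}\label{eq:tail}
|E_j|\le2,\qquad E_{j-1}=X_j+\frac{E_j}{R_j},\qquad\Lambda^{(j)}=\Lambda_{T_j}(S_j).
\end{equation}
Put $B=H^{d^2/s}$. By \eqref{eq:y} and \eqref{eq:R}, there is a non-random constant $C_0\ge1$ such that
\begin{equation}\label{eq:growth}
C_0^{-1}B^j\le R_j\le C_0B^j,\qquad\text{and so}\qquad T_j\le T_j^*:=C_0^jB^{j(j+1)/2}.
\end{equation}
Let $\sigma$ be the law of $X$. It has compact support, because $|X|\le2$.

\medskip\noindent\textbf{The support consists of singular matrices.}
Let $T=rT_{j-1}$ with $1\le r\le R_j$, and put $L=H^{j-1}$. By \eqref{eq:tail}, $\Lambda_T(X)=g_ru_{E_{j-1}}\Lambda^{(j-1)}$. This lattice contains the non-zero vectors
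\[
w_1=g_ru_{E_{j-1}}v_{j-1},\qquad w_2=g_ru_{E_{j-1}}v_j'=g_r\big(R_j^{-1}E_jy_j',\ y_j'\big).
\]
Since $r^{l/d}/R_j\le r^{-s/d}$, their lengths satisfy
\[
|w_1|\le3r^{l/d}L^{1-d},\qquad|w_2|\le3r^{-s/d}|y_j'|\ll r^{-s/d}L.
\]
As $s\ge2$, we have $l-s(d-1)\le-d$. Therefore
\[
\lambda_1(\Lambda_T(X))\le|w_1|^{s/d}|w_2|^{l/d}\ll L^{(l-s(d-1))/d}\le L^{-1}.
\]
Together with \eqref{eq:growth}, this shows that, for a non-random constant $C_1$,
\[
\lambda_1(\Lambda_T(X))\le C_1H^{-j}\qquad\text{for all }j\ge0\text{ and all }T\ge T_j^*.
\]
These conditions define a closed subset of $\Mat_{s,l}$, which lies in $\Sing_{s,l}$ by Lemma~\ref{l:dani}. Hence $\supp\sigma\subset\Sing_{s,l}$.

\medskip\noindent\textbf{The measure is $t$-spread.}
Fix a unit vector $b\in\R^l$, a vector $z\in\R^s$ and $0<\delta\le1$. Let $J\ge0$ be the largest integer with $T_J^*\le1/\delta$. Suppose that $|Xb-z|\le\delta$. Then, for $1\le j\le J$,
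\[
|S_jb-z|\le\delta+\frac2{T_j}\le\frac3{T_j}.
\]
Multiplying by $T_{j-1}$, we get
\begin{equation}\label{eq:event}
|W_jb-z_j|\le\frac3{R_j},\qquad\text{where }z_j=T_{j-1}(z-S_{j-1}b)-X_{*,j}b.
\end{equation}
The vector $z_j$ is determined by $X_1,\dots,X_{j-1}$, and the event \eqref{eq:event} is determined by $X_1,\dots,X_j$.

By \eqref{eq:angles}, there is a residue class $j_0$ modulo $P$ such that $\angle(b,\theta_j)>2\eta$ for all $j\not\equiv j_0$. For these $j$ we have $\dist(b,\R y_j')\ge\sin\eta$. By \eqref{eq:slab} and \eqref{eq:growth}, the conditional probability of \eqref{eq:event}, given $X_1,\dots,X_{j-1}$, is then at most $C_2B^{-sj}$ for a constant $C_2\ge1$. Successive conditioning yields
\[
\sigma\{X:|Xb-z|\le\delta\}\le\prod_{\substack{1\le j\le J\\j\not\equiv j_0}}C_2B^{-sj}
\le B^{-s(1-1/P)J^2/2+O(J+1)}.
\]
On the other hand, $\delta>1/T_{J+1}^*=B^{-J^2/2+O(J+1)}$. By \eqref{eq:P}, the probability above is $\ll\delta^t$, uniformly in $b$, $z$ and $\delta$.
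\end{proof}

\subsection{Proofs of the theorems}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
(1) This is Proposition~\ref{p:upper}.

(2) By transposition, we may assume that $l=sn/m$ is an integer. The inequality $s\le\kappa$ gives $s<m$ and $s+l\le n$. Let $0<t<s$. Choose $X$ and $(Y\ \ Z)$ independently, according to the measures on $\Bad_{s,l}$ and $\Bad_{m-s,n-l}$ provided by Lemma~\ref{l:frostman}. For unit vectors $b$ and $b'$, the quantities $|Xb-z|$ and $|Y^\top b'-z|$ are distances to affine subspaces of codimension $s$ in $\Mat_{s,l}$ and $\Mat_{m-s,n-l}$, respectively. So the laws of $X$ and $Y^\top$ are $t$-spread.

Let $\mu$ be the measure in Proposition~\ref{p:key}. Its support is the image of the product of the three compact supports under the continuous map \eqref{eq:family}. By Lemma~\ref{l:bad}, it is a compact subset of $\Bad_{m,n}$. Hence $\cdim\Bad_{m,n}\ge2t$. Now let $t\to s$.

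(3) We may assume that $m\le n$ and that $s=\lfloor\kappa\rfloor\ge1$. Put $l=n-s$, so that $h=0$, and let $0<t<s$. Let $Y$ be uniformly distributed in a ball.

If $s<\kappa$, let $X$ also be uniformly distributed in a ball. If $s=\kappa$, then $l=sn/m\ge s$. Moreover $s\ge2$, since $\kappa=1$ only for $m=n=2$. In this case we let $X$ have the law given by Proposition~\ref{p:singular}.

In both cases, Lemma~\ref{l:sing} shows that the measure $\mu$ in Proposition~\ref{p:key} is supported on a compact subset of $\Sing_{m,n}$. Hence $\cdim\Sing_{m,n}\ge2t$, and we let $t\to s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\kappa$ is an integer, then so is $\kappa n/m=n-\kappa$. Thus Theorem~\ref{thm:bounds}(2) applies with $s=\kappa$. Its lower bound, and that of part (3), match the upper bound in part (1).
\end{proof}

\end{document}
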